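\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\GU}{GU}
\DeclareMathOperator{\UU}{U}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Af}{\mathbb A_{\mathrm f}}
\newcommand{\G}{\mathrm G}
\newcommand{\D}{\mathcal D}
\newcommand{\bs}{\backslash}

\begin{document}

\title[Fake Grassmannians $\Gr(2,4)$]{Fake Grassmannians $\Gr(2,4)$ and a smallest compact ball quotient of dimension three}
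\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $X$ be a bounded symmetric domain of complex dimension $n$, and let $X_u$ be its compact dual. A torsion-free cocompact lattice $\Gamma$ in the identity component of the automorphism group of $X$ defines a smooth projective variety $M=\Gamma\bs X$. By Hirzebruch proportionality \cite{Hir}, the Euler characteristic of $M$ has sign $(-1)^n$, is proportional to the volume, and satisfies
\begin{equation}\label{eq:prop}
\chi(M)=\chi(\mathcal O_M)\,\chi(X_u).
\end{equation}
Thus $|\chi(M)|\ge\chi(X_u)$, and in case of equality $M$ has the least volume among all such quotients of $X$. One calls $M$ a \emph{fake $X_u$} if it has the Betti numbers of $X_u$.

The first fake projective plane is due to Mumford \cite{Mum}, and all of them were determined in \cite{PY07,CS}. Prasad and Yeung constructed fake $\PP^4$'s and fake Grassmannians $\Gr(2,5)$ in \cite{PY09}. They proved in \cite{PY09,PY12} that an irreducible $X_u$ has no arithmetic fake unless it is of type $\mathrm A_r$ with $r\le4$. The sign of $\chi(M)$ excludes $\PP^1$ and $\PP^3$. This leaves one space undecided, the Grassmannian $\Gr(2,4)$, which is also the quadric of dimension four. In \cite{PYA3} they reduced the problem in type $\mathrm A_3$ to a few cases. To our knowledge no example has been found.

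The other domain of type $\mathrm A_3$ is the ball of dimension three. For the $n$-ball the bound $|\chi(M)|\ge n+1$ is attained if $n=1,2,4$, by curves of genus two and by the fake projective spaces above. We know of no earlier example for $n=3$.

In this article we settle both questions.

\begin{theorem}\label{thm:vol}
There are torsion-free cocompact arithmetic lattices $\Gamma_3,\Gamma_7\subset\PU(2,2)$ and $\Gamma_{3,7}\subset\PU(3,1)$ whose quotients satisfy
\[
\chi(M_3)=\chi(M_7)=6,\qquad \chi(M_{3,7})=-4 .
\]
Each of these manifolds has the least possible volume for its domain. In particular, the minimal volume of a compact complex hyperbolic manifold of complex dimension $3$, arithmetic or not, is $32\pi^3/3$ (in holomorphic sectional curvature $-1$).
\end{theorem}

Each lattice is derived from a principal arithmetic subgroup $\Lambda_S$, where $S$ is the set of primes shown in the subscript. The covolumes are listed in Table~\ref{tab:covol}.

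\begin{table}[ht]
\centering
\begin{tabular}{cccr}
$S$ & Lie group & Covolume of $\Lambda_S$ & $\chi(M_S)$\\[2pt]
\hline\\[-9pt]
$\{3\}$ & $\SU(2,2)$ & $1/12$ & $6$\\
$\{7\}$ & $\SU(2,2)$ & $1/5$ & $6$\\
$\{3,7\}$ & $\SU(3,1)$ & $4$ & $-4$\\[5pt]
\end{tabular}
\caption{Covolumes and Euler characteristics}\label{tab:covol}
\end{table}

For the two fourfolds the volume determines the cohomology.

\begin{theorem}\label{thm:fake}
The varieties $M_3$ and $M_7$ are incommensurable fake Grassmannians $\Gr(2,4)$. Consequently, the irreducible compact Hermitian symmetric spaces that have an arithmetic fake are exactly $\PP^2$, $\PP^4$, $\Gr(2,4)$ and $\Gr(2,5)$.
\end{theorem}

We follow the strategy that Emery and Kellerhals \cite{EK} used for $\mathrm{Spin}(1,5)$, another real form of type $\mathrm A_3$. They compute a covolume exactly with Prasad's formula \cite{Pra}, pass to the normalizer, and identify geometric objects from the fact that their volume lies at the bottom of the spectrum. Here the bottom of the spectrum is given by \eqref{eq:prop}, and what gets identified is the cohomology.

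The field $\Q(\sqrt{-7})$ and a division algebra ramified above $2$ already appear in \cite{PY07,PY09}, in odd degree. In degree four the group may also fail to be quasisplit at primes that do not split in this field. We make this happen at $3$, at $7$, or at both. The covolume is then multiplied by $20$, by $48$, or by their product, while most or all of the torsion disappears. The odd cohomology is handled with a theorem of Kottwitz \cite{Kot}, in the manner of Clozel \cite{Clo93}. Uniqueness is discussed in \S\ref{sec:rmks}.

\section{Construction and properties of $\Lambda_S$}\label{sec:constr}

Let $\ell=\Q(\sqrt{-7})$ and $\alpha=\frac{1+\sqrt{-7}}2$. This field has class number one and its units are $\pm1$. The prime $2=\alpha\bar\alpha$ splits, $3$ is inert, and $7$ is the only ramified prime. Until the end of \S\ref{sec:proof-2}, $S$ denotes one of the sets $\{3\}$, $\{7\}$, $\{3,7\}$. We write $\Delta$ for the central division algebra over $\Q_2$ of invariant $1/4$.

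\begin{prop}\label{prop:exist}
There are a central division algebra $\D$ of degree $4$ over $\ell$ and an involution $\sigma$ of the second kind on $\D$ such that the $\Q$-group $\G=\SU(\D,\sigma)$ has the following properties:
\begin{enumerate}
\item $\G(\Q_2)\cong\SL_1(\Delta)$;
\item at an odd prime $p$, the group $\G$ is quasisplit if and only if $p\notin S$;
\item $\G(\R)\cong\SU(2,2)$ if $|S|=1$, and $\G(\R)\cong\SU(3,1)$ if $|S|=2$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider inner forms of the quasisplit group $\SU_4$ attached to $\ell/\Q$. A family of local forms, almost all quasisplit, comes from a form over $\Q$ if and only if the sum of its local invariants vanishes in $\Z/2\Z$ \cite[\S2]{Clo91}. The invariants are:
\begin{itemize}
\item $j$, at a split prime where the algebra has Hasse invariant $j/4$;
\item $0$ or $1$ at a nonsplit prime, according as the form is quasisplit or not;
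\item $a$, for the real form $\SU(a,4-a)$.
\end{itemize}
For our data the sum is $1+|S|+a$, which is even. The resulting group has the form $\SU(\D,\sigma)$ with $\D$ central simple of degree $4$ over $\ell$, and $\D$ is a division algebra by (1).
\end{proof}

By (1) the group $\G$ is anisotropic, so its arithmetic subgroups are cocompact.

Let $p$ be odd and $\ell_p=\ell\otimes\Q_p$. Then $\D\otimes\Q_p\cong\End(V_p)$, where $V_p$ is free of rank $4$ over $\ell_p$. The involution $\sigma$ is adjoint to a Hermitian form $h_p$, which is hyperbolic if and only if $p\notin S$. We choose a lattice $L_p\subset V_p$ as follows.
\begin{itemize}
\item If $p=3\in S$, then $L_3$ has Gram matrix $\operatorname{diag}(1,1,1,3)$.
\item If $p=7\in S$, then $L_7$ has Gram matrix $\operatorname{diag}(1,1,1,-1)$.
\item If $p=7\notin S$, then $L_7$ is $\sqrt{-7}$ times its dual.
\item In all other cases $L_p$ has an orthonormal basis.
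\end{itemize}
For almost all $p$ we take $\End(L_p)$ to be the completion of one fixed order of $\D$. Let $P_p$ be the stabilizer of $L_p$ in $\G(\Q_p)$, and let $P_2=\G(\Q_2)$. These parahoric subgroups form a coherent collection, and we put
\[
\Lambda_S=\G(\Q)\cap\prod_pP_p .
\]
By strong approximation $\Lambda_S$ is dense in $\prod_pP_p$.

Let $\mu$ be the Haar measure on $\G(\R)$ used in \cite{Pra}, for which the compact form has volume one. By \cite[\S4]{BP}, the Euler characteristic of a cocompact lattice $\Lambda\subset\G(\R)$, in the sense of Wall, is
\begin{equation}\label{eq:chi}
\chi(\Lambda)=
\begin{cases}
\ \ 6\,\mu(\Lambda\bs\G(\R)) &\text{for }\SU(2,2),\\
-4\,\mu(\Lambda\bs\G(\R)) &\text{for }\SU(3,1).
\end{cases}
\end{equation}

\begin{prop}\label{prop:covol}
The covolume of $\Lambda_S$ is $1/12$, $1/5$ or $4$, according as $S$ is $\{3\}$, $\{7\}$ or $\{3,7\}$.
\end{prop}

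\begin{proof}
Let $\varepsilon$ be the quadratic character of $\ell$. Prasad's formula \cite[Theorem 3.7]{Pra} in type ${}^2\mathrm A_3$ reads
\begin{equation}\label{eq:prasad}
\mu(\Lambda_S\bs\G(\R))=7^{5/2}\,\frac{1!\,2!\,3!}{(2\pi)^9}\,\zeta(2)L(3,\varepsilon)\zeta(4)\prod_p\lambda_p ,
\end{equation}
where
\[
\lambda_p=p^{(\dim \mathrm M_p-\dim\mathcal M_p)/2}\,\frac{|\mathcal M_p(\F_p)|}{|\mathrm M_p(\F_p)|}.
\]
Here $\mathrm M_p$ is the reductive quotient of $P_p$. The group $\mathcal M_p$ is $\SL_4$, $\SU_4$ or $\Sp_4$, according as $p$ is split, inert or ramified in $\ell$.

We have $\zeta(2)\zeta(4)=\pi^6/540$ and $L(3,\varepsilon)=32\pi^3/7^{7/2}$. So the factor in front of $\prod\lambda_p$ equals $1/5040$. For odd $p\notin S$ we have $\mathrm M_p=\mathcal M_p$ and $\lambda_p=1$. The other factors are:
\[
\begin{array}{c|c|c|l}
p & \mathrm M_p(\F_p) & \dim\mathrm M_p & \lambda_p\\ \hline
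2 & \F_{16}^\times & 3 & (2-1)(2^2-1)(2^3-1)=21\\
3\in S & \mathrm S(\UU_3\times\UU_1)(\F_3) & 9 & (3^4-1)/(3+1)=20\\
7\in S & \SO_4^-(\F_7) & 6 & 7^2-1=48
\end{array}
\]
In the last line, the quadratic space $L_7/\sqrt{-7}L_7$ is nonsplit because its determinant $-1$ is not a square in $\F_7$. Multiplying these factors gives the three values.
\end{proof}

We now enlarge $\Lambda_S$. Let $\GU$ be the $\Q$-group of elements $x$ of $\D$ such that $\nu(x)=\sigma(x)x$ is an invertible scalar from the base field. The reduced norm satisfies $N_{\ell/\Q}(\Nrd x)=\nu(x)^4$. Put
\[
\widetilde N_S=\{x\in\GU(\Q)\mid \nu(x)>0\text{ and } xL_p=L_p\text{ for all odd }p\}.
\]
The scalars in this group are the numbers $\pm\alpha^i\bar\alpha^j$. Let $N_S$ be the quotient of $\widetilde N_S$ by these scalars. It is a subgroup of $\PU(2,2)$ or $\PU(3,1)$, and it contains $\overline\Lambda_S=\Lambda_S/\{\pm1\}$.

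The reduced norm maps $\widetilde N_S$ into
\[
A=\{\pm\alpha^i\bar\alpha^j\mid i+j\equiv0 \bmod 4\},
\]
with kernel $\Lambda_S$. It maps the scalars onto $A_0=\langle\alpha^4,\bar\alpha^4\rangle$. Hence $N_S/\overline\Lambda_S$ embeds in $A/A_0\cong\Z/2\Z\times\Z/4\Z$.

\begin{prop}\label{prop:index}
If $7\in S$, then $\Nrd\colon\widetilde N_S\to A$ is surjective. In particular $[N_S:\overline\Lambda_S]=8$.
\end{prop}

\begin{proof}
Let $a\in A$, with $N_{\ell/\Q}(a)=2^{4m}$. The equations $\nu(x)=2^m$ and $\Nrd x=a$ define a $\G$-torsor $Y\subset\GU$. It has a real point, namely $2^{m/2}u$ for a unitary matrix $u$ of determinant $a/4^m$. By the Hasse principle for simply connected groups \cite[Theorem 6.6]{PR}, it has a rational point. By strong approximation \cite[Theorem 7.12]{PR}, $Y(\Q)$ is dense in $Y(\Af)$.

It therefore suffices to find, for each odd $p$, a point of $Y(\Q_p)$ that preserves $L_p$. The number $2^m$ is the norm of a unit $z$ of $\ell_p$. This is automatic for $p\ne7$, and holds for $p=7$ because $2$ is a square in $\Z_7$. Since $7\in S$, every $L_p$ has an orthogonal basis. In this basis $z\cdot\operatorname{diag}(az^{-4},1,1,1)$ is such a point.
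\end{proof}

\section{Proof of Theorem \ref{thm:vol}}\label{sec:proof-1}

We first locate the torsion in $N_S$.

\begin{prop}\label{prop:torsion}
An element of prime order in $N_S$ has a representative $x\in\widetilde N_S$ for which one of the following holds:
\begin{enumerate}
\item $x\in\Lambda_S$ has order $5$, and $3\notin S$;
\item $x\in\Lambda_S$ has order $3$, and $7\notin S$;
\item $x^2=-1$, and $7\notin S$;
\item $x^2=\pm2$, and $3\notin S$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $r$ be the order of the element. Suppose first that $r$ is odd. Since $N_S/\overline\Lambda_S$ is a $2$-group, there is a representative $x\in\Lambda_S$ of order $r$. Then $\ell(x)$ is a subfield of $\D$, so its degree over $\ell$ divides $4$. This degree is $r-1$ if $r\neq7$, and $3$ if $r=7$. Hence $r$ is $3$ or $5$.

Suppose next that $r=2$. Then $x^2=\pm\alpha^i\bar\alpha^j$, and $2^{i+j}=\nu(x)^2$ shows that $i+j$ is even. After multiplying $x$ by a scalar of $\widetilde N_S$ we have $x^2\in\{\pm1,\pm2\}$. The value $1$ is impossible because $\D$ is a division algebra. Note that $\nu(x)=1$ if $x^2=-1$, and $\nu(x)=2$ if $x^2=\pm2$.

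It remains to prove the conditions on $S$. In cases (2)--(4) the reduced characteristic polynomial of $x$ is the square of its minimal polynomial over $\ell$, so each of the two eigenvalues has multiplicity two.

\smallskip
(1) If $3\in S$, then $P_3$ is an extension of a group of order $|\UU_3(\F_3)|=2^7\cdot3^3\cdot7$ by a pro-$3$ group. It has no element of order $5$.

\smallskip
(2) Let $7\in S$. Then $x$ induces an isometry of the nonsplit quadratic space $Q=L_7/\sqrt{-7}L_7$ over $\F_7$, and $x^2+x+1=0$. So $x$ is diagonalizable on $Q$, with eigenvalues $2,2,4,4$. As $2^2\ne1$, the eigenspace for $2$ is a totally isotropic plane. This contradicts the fact that $Q$ is nonsplit.

\smallskip
(3) Let $7\in S$. Again $x$ induces an isometry of $Q$. From $x^2=-1$ it follows that $xv$ is orthogonal to $v$ for every $v\in Q$. Hence $Q$ has an orthogonal basis of the form $u,xu,v,xv$. Its determinant is then a square, a contradiction.

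\smallskip
(4) The unramified extension $\ell_3$ of $\Q_3$ contains a square root $t$ of $x^2=\pm2$. Since $-2$ is a square in $\Q_3$ and $2$ is not, we have $t\bar t=-2$ in both cases. If $u$ and $v$ lie in the $t$-eigenspace of $x$ in $V_3$, then
\[
2\,h_3(u,v)=h_3(xu,xv)=-2\,h_3(u,v).
\]
So this plane is totally isotropic. Thus $h_3$ is hyperbolic, that is, $3\notin S$.
\end{proof}

We can now define the three lattices. We use the place $(\alpha)$ to embed $\D$ in a division algebra over $\Q_2$. The elements whose reduced norm is a unit at this place have a reduction in $\F_{16}^\times$. This reduction map is surjective on $\Lambda_S$. Its kernel lies in a pro-$2$ group and contains $-1$. Write $C_3$ and $C_5$ for the subgroups of orders $3$ and $5$ of $\F_{16}^\times$.

\subsection*{The lattice $\Gamma_{3,7}$}
Let $S=\{3,7\}$ and $\Gamma_{3,7}=N_S$. This group is torsion-free by Proposition~\ref{prop:torsion}. By \eqref{eq:chi} and Proposition~\ref{prop:covol}, we have $\chi(\Lambda_S)=-16$, so $\chi(\overline\Lambda_S)=-32$. Proposition~\ref{prop:index} gives
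\[
\chi(\Gamma_{3,7})=-32/8=-4 .
\]

\subsection*{The lattice $\Gamma_7$}
Let $S=\{7\}$, and let $U\subset\widetilde N_S$ be the subgroup of elements of reduced norm $\pm1$. Its scalars are $\pm1$, and $[U:\Lambda_S]=2$ by Proposition~\ref{prop:index}. The elements of $U$ with reduction in $C_3$ form a subgroup $U'$ of index $5$. Put $\Gamma_7=U'/\{\pm1\}$.

We check that $\Gamma_7$ is torsion-free. Cases (2) and (3) of Proposition~\ref{prop:torsion} do not occur, since $7\in S$. In case (1) the reduction of $x$ has order $5$, so $\pm x\notin U'$. In case (4) we have $\Nrd x=4=\alpha^2\bar\alpha^2\notin\pm A_0$, so no scalar multiple of $x$ lies in $U$.

Since $\chi(\Lambda_S)=6/5$, we obtain
\[
\chi(\Gamma_7)=\tfrac65\cdot\tfrac12\cdot5\cdot2=6 .
\]

\subsection*{The lattice $\Gamma_3$}
Let $S=\{3\}$. The group $P_3$ acts on $L_3^\#/L_3\cong\F_9$, where $L_3^\#$ is the dual lattice. This gives a surjection of $P_3$ onto the group $\UU_1(\F_3)$ of order $4$. Combined with the reduction at $2$, it yields a homomorphism
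\[
\Lambda_S\longrightarrow\F_{16}^\times/C_5\times\UU_1(\F_3),
\]
which is surjective by strong approximation. Let $\Gamma_3$ be its kernel, of index $12$.

The only element of order $2$ in $\D^\times$ is $-1$, and it has nontrivial image in the second factor. An element of order $3$ has nontrivial image in the first factor. By Proposition~\ref{prop:torsion}, no other prime order occurs in $\Lambda_S$. So $\Gamma_3$ is torsion-free and embeds in $\PU(2,2)$. Since $\chi(\Lambda_S)=1/2$, we obtain
\[
\chi(\Gamma_3)=\tfrac12\cdot12=6 .
\]

\medskip
We have $\chi(\Gr(2,4))=6$ and $\chi(\PP^3)=4$, so the three volumes are minimal by \eqref{eq:prop}. By the Gauss--Bonnet formula, a compact quotient $M$ of the $3$-ball of holomorphic sectional curvature $-1$ has volume $(4\pi)^3|\chi(M)|/4!$. For $M_{3,7}$ this is $32\pi^3/3$. Theorem~\ref{thm:vol} is proved.

\section{Proof of Theorem \ref{thm:fake}}\label{sec:proof-2}

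Let $S=\{3\}$ or $\{7\}$, and let $X$ be the symmetric domain of $\G(\R)=\SU(2,2)$. The group $\GU$ is one of those studied in \cite{Kot}: it is the group of unitary similitudes of a division algebra. For a neat compact open subgroup $K\subset\GU(\Af)$, the Shimura variety $\mathrm{Sh}_K$ is smooth and projective of dimension $4$, and is defined over a subfield of $\ell$. Fix a prime $q$ and an isomorphism $\overline\Q_q\cong\C$. The \'etale cohomology decomposes as
\[
H^i(\mathrm{Sh}_K,\overline\Q_q)=\bigoplus_{\Pi}\Pi^K\otimes W^i(\Pi),
\]
where $\Pi$ runs over finite parts of automorphic representations of $\GU$ that are cohomological for trivial coefficients, and $W^i(\Pi)$ is a Galois representation.

If $p$ is odd and split in $\ell$, then $\GU(\Q_p)\cong\GL_4(\Q_p)\times\Q_p^\times$. An unramified component $\Pi_p$ thus has Satake parameters $(t_1,\dots,t_4;s)$. For signature $(2,2)$, the representation of the dual group attached to the Shimura datum is the second exterior power on $\GL_4$, twisted by a character of $\GL_1$.

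Kottwitz's theorem \cite[Theorem 1]{Kot} then says the following. For each $\Pi$ there is an integer $a(\Pi)$ such that, for almost all split primes $p$ and all $m\ge1$,
\begin{equation}\label{eq:kot}
\sum_i(-1)^i\tr\big(\Phi_p^m\mid W^i(\Pi)\big)=a(\Pi)\sum_{1\le j<k\le4}\big(p^2s\,t_jt_k\big)^m .
\end{equation}
Here $\Phi_p$ is a geometric Frobenius element above $p$. Depending on conventions, $s$ or all the $t_j$ may have to be inverted; this does not affect the argument below.

\begin{prop}\label{prop:odd}
The odd Betti numbers of $\mathrm{Sh}_K$ vanish.
\end{prop}

\begin{proof}
Let $\Pi$ occur in the cohomology, and let $p$ be a large split prime. By Deligne's theorem \cite{Del}, the eigenvalues of $\Phi_p$ on $W^i(\Pi)$ have absolute value $p^{i/2}$. So there is no cancellation between different degrees on the left side of \eqref{eq:kot}. Since \eqref{eq:kot} holds for all $m$, we conclude that $a(\Pi)\neq0$. We also conclude that $W^i(\Pi)\ne0$ exactly when one of the six numbers $p^2s\,t_jt_k$ has absolute value $p^{i/2}$, and that $(-1)^i$ is then the sign of $a(\Pi)$.

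The central character of $\Pi$ has finite order, and $\GU$ is anisotropic modulo its centre. Hence $\Pi_p$ is unitary. Therefore $|s|=1$, and the multiset of the $|t_j|$ is invariant under inversion. Ordering the $t_j$ by absolute value, we get $|t_1t_4|=1$. Thus $W^4(\Pi)\ne0$ and $a(\Pi)>0$. It follows that $W^i(\Pi)=0$ for all odd $i$.
\end{proof}

Let $M$ be $M_3$ or $M_7$. One component of $\mathrm{Sh}_K(\C)$ is the quotient of $X$ by the group of $x\in\GU(\Q)\cap K$ with $\nu(x)>0$. For such an $x$ we have $\nu(x)=1$, and $\Nrd x$ is a unit of $\ell$. If $K$ is small enough, then $\Nrd x=1$, and $x$ satisfies the congruence conditions that define $\Gamma_3$, respectively $U'$. So this component is a finite cover of $M$. By Proposition~\ref{prop:odd}, the odd Betti numbers of $M$ vanish, and Theorem~\ref{thm:vol} gives
\[
\dim H^*(M;\C)=\chi(M)=6 .
\]

The invariant differential forms on $X$ are harmonic. They define an injective homomorphism of graded rings
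\[
H^*(\Gr(2,4);\C)\longrightarrow H^*(M;\C).
\]
The source also has dimension $6$, so this map is an isomorphism. Hence $M$ is a fake $\Gr(2,4)$.

Commensurable arithmetic lattices determine isomorphic $\Q$-groups. The groups underlying $\Gamma_3$ and $\Gamma_7$ are not isomorphic over $\Q_3$, so $M_3$ and $M_7$ are incommensurable. The last assertion of Theorem~\ref{thm:fake} now follows from the results of \cite{Mum,PY09,PY12} recalled in the introduction.

\section{Remarks on uniqueness}\label{sec:rmks}

Every lattice in $\PU(2,2)$ is arithmetic, by Margulis's theorem. For lattices defined over $\Q$, the volume alone singles out the two commensurability classes found above. Restrictions of this kind are the subject of \cite{PYA3}; we give a direct argument.

\begin{prop}\label{prop:uniq}
Let $\Gamma\subset\PU(2,2)$ be a torsion-free cocompact lattice with $\chi(\Gamma)=6$ whose field of definition is $\Q$. Then, up to an automorphism of $\PU(2,2)$, it is commensurable with $\Gamma_3$ or $\Gamma_7$.
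\end{prop}

\begin{proof}
The associated group is $\G=\SU(\D,\sigma)$, where now $\D$ is any central simple algebra of degree $4$ over an imaginary quadratic field $\ell$. By \cite[Propositions 1.4 and 2.9]{BP}, $\Gamma$ lies in the normalizer $N\subset\PU(2,2)$ of the image $\overline\Lambda$ of a principal arithmetic subgroup $\Lambda$, and $N/\overline\Lambda$ is a $2$-group. By \eqref{eq:chi}, the numerator of the covolume of $\Lambda$ is therefore a power of $2$.

Using the functional equations, Prasad's formula gives this covolume as
\[
\frac{|L(-2,\varepsilon)|}{2^8\cdot3^2\cdot5}\prod_p\lambda_p .
\]
The number $L(-2,\varepsilon)$ is an integer, except for $\ell=\Q(\sqrt{-1})$, $\Q(\sqrt{-3})$ and $\Q(\sqrt{-7})$, where it is $-1/2$, $-2/9$ and $-16/7$ respectively \cite{Car}. The reductive quotients of the parahoric subgroups can be read off from the local Dynkin diagrams \cite{Tits}. One finds that $\lambda_p$ is an integer, and that one of the following holds.
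\begin{itemize}
\item The prime $p$ is unramified in $\ell$, and $P_p$ is hyperspecial.
\item The prime $p$ is split, and $\lambda_p$ is $(p+1)(p^2+1)$ or a multiple of $p^2+p+1$. The latter holds whenever $\D$ ramifies above $p$.
\item The prime $p$ is inert, and $\lambda_p$ is a multiple of $p^2-p+1$.
\item The prime $p$ is inert, $\G$ is not quasisplit at $p$, $P_p$ is maximal, and $\lambda_p=(p-1)(p^2+1)$.
\item The prime $p$ is ramified, and either $\mathrm M_p$ is $\Sp_4$ or $\SO_4^-$, or $\lambda_p$ is a multiple of $p^2+1$.
\end{itemize}

Since $\G$ is anisotropic and has signature $(2,2)$, the algebra $\D$ is not a matrix algebra over $\ell$. So it ramifies above some split prime $p$. The number $p^2+p+1$ is odd, exceeds $3$, and is divisible by neither $5$ nor $9$. It thus has a prime factor at least $7$, which must cancel against the denominator. This forces $\ell=\Q(\sqrt{-7})$ and $p^2+p+1\in\{7,21\}$, so $p=2$.

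It follows that the odd part of $\prod_{p\ne2}\lambda_p$ divides $45$. For odd $p$ this excludes the factors $p^2\pm p+1$, and it allows the factor $p^2+1$ only for $p=3$. Hence the set $S$ of odd primes at which $\G$ is not quasisplit lies in $\{3,7\}$, and at all odd primes $P_p$ is of the type chosen in \S\ref{sec:constr}.

Suppose that $\G(\Q_2)\cong\SL_1(\Delta)$. The parity condition in the proof of Proposition~\ref{prop:exist} gives $|S|=1$. By the Hasse principle for inner forms \cite[Theorem 6.22]{PR}, $\G$ is one of the two groups used for $\Gamma_3$ and $\Gamma_7$.

Otherwise $\G(\Q_2)\cong\SL_2(B)$ for the quaternion division algebra $B$ over $\Q_2$, and $|S|$ is even. If $S$ were empty, the same Hasse principle would identify $\G$ with the group of a hyperbolic Hermitian plane over a quaternion algebra, which is isotropic. So $S=\{3,7\}$. Now $\lambda_2$ is $7$ if $P_2$ is maximal, and $35$ otherwise. As $\lambda_3=20$, only the first value is allowed. The covolume is then $7\cdot20\cdot48/5040=4/3$, so $\chi(\overline\Lambda)=16$.

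An element of $N$ is represented by some $x\in\GU(\Q)$ with $\nu(x)>0$ that maps each $L_p$ to a scalar multiple of itself. Since $\ell$ has class number one, we may rescale $x$ so that it preserves every $L_p$. As in \S\ref{sec:constr}, the reduced norm then embeds $N/\overline\Lambda$ in $A/A_0$. Moreover $x$ fixes a vertex of the tree of $\SL_2(B)$, so the valuation of $\Nrd x$ at $\alpha$ is even. Hence $[N:\overline\Lambda]\le4$, and $\chi(N)\in\{4,8,16\}$. This contradicts $6=\chi(\Gamma)=[N:\Gamma]\,\chi(N)$.
\end{proof}

We have not counted the fake Grassmannians within these two classes, and we have not decided whether there are further ones defined over larger fields.

\begin{thebibliography}{99}

\bibitem{BP} A. Borel and G. Prasad, \emph{Finiteness theorems for discrete subgroups of bounded covolume in semi-simple groups}, Publ. Math. IH\'ES \textbf{69} (1989), 119--171.

\bibitem{Car} L. Carlitz, \emph{Arithmetic properties of generalized Bernoulli numbers}, J. Reine Angew. Math. \textbf{202} (1959), 174--182.

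\bibitem{CS} D. Cartwright and T. Steger, \emph{Enumeration of the 50 fake projective planes}, C. R. Math. Acad. Sci. Paris \textbf{348} (2010), 11--13.

\bibitem{Clo91} L. Clozel, \emph{Repr\'esentations galoisiennes associ\'ees aux repr\'esentations automorphes autoduales de $\GL(n)$}, Publ. Math. IH\'ES \textbf{73} (1991), 97--145.

\bibitem{Clo93} L. Clozel, \emph{On the cohomology of Kottwitz's arithmetic varieties}, Duke Math. J. \textbf{72} (1993), 757--795.

\bibitem{Del} P. Deligne, \emph{La conjecture de Weil. I}, Publ. Math. IH\'ES \textbf{43} (1974), 273--307.

\bibitem{EK} V. Emery and R. Kellerhals, \emph{The three smallest compact arithmetic hyperbolic $5$-orbifolds}, Algebr. Geom. Topol. \textbf{13} (2013), 817--829.

\bibitem{Hir} F. Hirzebruch, \emph{Automorphe Formen und der Satz von Riemann--Roch}, Symposium internacional de topolog\'ia algebraica, Mexico City, 1958, 129--144.

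\bibitem{Kot} R. Kottwitz, \emph{On the $\lambda$-adic representations associated to some simple Shimura varieties}, Invent. Math. \textbf{108} (1992), 653--665.

\bibitem{Mum} D. Mumford, \emph{An algebraic surface with $K$ ample, $(K^2)=9$, $p_g=q=0$}, Amer. J. Math. \textbf{101} (1979), 233--244.

\bibitem{PR} V. Platonov and A. Rapinchuk, \emph{Algebraic groups and number theory}, Academic Press, 1994.

\bibitem{Pra} G. Prasad, \emph{Volumes of $S$-arithmetic quotients of semi-simple groups}, Publ. Math. IH\'ES \textbf{69} (1989), 91--117.

\bibitem{PY07} G. Prasad and S.-K. Yeung, \emph{Fake projective planes}, Invent. Math. \textbf{168} (2007), 321--370.

\bibitem{PY09} G. Prasad and S.-K. Yeung, \emph{Arithmetic fake projective spaces and arithmetic fake Grassmannians}, Amer. J. Math. \textbf{131} (2009), 379--407.

\bibitem{PY12} G. Prasad and S.-K. Yeung, \emph{Nonexistence of arithmetic fake compact Hermitian symmetric spaces of type other than $A_n$ ($n\le4$)}, J. Math. Soc. Japan \textbf{64} (2012), 683--731.

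\bibitem{PYA3} G. Prasad and S.-K. Yeung, \emph{Arithmetic fake compact Hermitian symmetric spaces of type $A_3$}, preprint.

\bibitem{Tits} J. Tits, \emph{Reductive groups over local fields}, Proc. Sympos. Pure Math. \textbf{33}, Part 1, Amer. Math. Soc., 1979, 29--69.

\end{thebibliography}

\end{document}
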